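\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bn}{\mathbf{n}}

\begin{document}
\title{Goldbach's problem for very smooth numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11P55, 11N25}
\begin{abstract}
Let $y\ge(\log\log x)^C$, where $C$ is a suitable constant. We show that almost every even $y$-smooth number up to $x$ is a sum of two primes, in the number of ways predicted by Hardy and Littlewood. Bounds for the exceptional set in Goldbach's problem apply only when $y$ exceeds a power of $\log x$. The same conclusion holds for sums of four squares and of eight cubes of primes. The main new ingredient is an inequality for the Fourier coefficients of an arbitrary bounded function at smooth frequencies.
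\end{abstract}
\maketitle

\section{Introduction}
Let $k\in\{1,2,3\}$ and $s=2^k$, and put
\begin{equation}
R(n)=\sum_{p_1^k+\dots+p_s^k=n}(\log p_1)\cdots(\log p_s),
\end{equation}
where the $p_i$ are prime. We call $n$ \textit{admissible} if $n$ is even (for $k=1$ and $k=3$) or if $n\equiv4\pmod{24}$ (for $k=2$). This paper concerns the following problem.

\begin{conjecture}[Goldbach and Waring--Goldbach Conjectures]
We have $R(n)>0$ for every sufficiently large admissible $n$.
\end{conjecture}

Vinogradov and Hua proved the corresponding statements with $s+1$ primes (see \cite{Hua}). With $s$ primes all three cases are open.

The conjecture is known to hold for almost all $n$. When $k=1$, Montgomery and Vaughan \cite{MV} showed that there are $O(x^\theta)$ exceptions up to $x$ for some $\theta<1$, and Pintz \cite{Pintz} obtained $\theta=0.72$. Hardy and Littlewood \cite{HL} showed that the generalized Riemann hypothesis allows any $\theta>1/2$.

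One can also ask for the conjecture to hold for almost all members of a given thin sequence. For $k=1$, Perelli \cite{Perelli} and Br\"udern, Kawada and Wooley \cite{BKW} treated the values of polynomials. Br\"udern and Perelli \cite{BP} treated $2\lfloor\exp((\log m)^\gamma)\rfloor$ for $1<\gamma<3/2$, a sequence with more than $\exp((\log x)^{2/3})$ terms up to $x$.

The smooth numbers give a natural scale of such sequences, running from all the integers down to the powers of two. Let $\mathcal S(x,y)$ be the set of positive integers $n\le x$ with no prime factor above $y$, and let $\Psi(x,y)$ be its size. For fixed $\kappa\ge1$ we have
\begin{equation}\label{eq:PsiSize}
\Psi(x,(\log x)^\kappa)=x^{1-1/\kappa+o(1)}
\end{equation}
(see \cite[Chapter III.5]{Tenenbaum}). A bound $O(x^\theta)$ for the exceptional set therefore deals with $\kappa>1/(1-\theta)$. No bound of this shape, whatever the value of $\theta>0$, gives any information when $y\le\log x$.

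\section{Statement of Results}
The expected size of $R(n)$ is
\begin{equation}
M(n)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\mathfrak S(n)\,n^{s/k-1}.
\end{equation}
Here $\mathfrak S(n)$ is the singular series \eqref{eq:Singular}, which is $\gg1$ for admissible $n$.

\begin{theorem}\label{thm:Main}
There is an absolute constant $C$ with the following property. Let $A>0$, let $x$ be large and let $y\ge(\log\log x)^C$. Then all but $O_A(\Psi(x,y)(\log x)^{-A})$ of the integers $n\in\mathcal S(x,y)$ satisfy
\begin{equation}\label{eq:Asymptotic}
|R(n)-M(n)|\le n^{s/k-1}(\log x)^{-A}.
\end{equation}
In particular, almost all admissible $n\in\mathcal S(x,y)$ have $R(n)>0$.
\end{theorem}

Table \ref{tab:Ranges} compares this with what the exceptional set bounds above give for sums of two primes.

\begin{table}[h]
\caption{Ranges in which almost all even $n\in\mathcal S(x,y)$ are sums of two primes}
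\label{tab:Ranges}
\begin{tabular}{|l|l|}
\hline
Source & Range\\
\hline
Pintz \cite{Pintz} & $y\ge(\log x)^{25/7+\epsilon}$\\
Hardy and Littlewood \cite{HL}, assuming GRH & $y\ge(\log x)^{2+\epsilon}$\\
Theorem \ref{thm:Main} & $y\ge(\log\log x)^{C}$\\
\hline
\end{tabular}
\end{table}

At the lower end of our range $\mathcal S(x,y)$ has only $\exp((\log\log x)^{O(1)})$ elements, so it is far thinner than the sequences in \cite{BKW,BP,Perelli}. It also follows that there are infinitely many pairs of primes $p,p'$ for which $p+p'$ has no prime factor above $(\log\log(p+p'))^{C+1}$.

We deduce Theorem \ref{thm:Main} from a general inequality. For $F$ on $\mathbb R/\mathbb Z$ we write $\widehat F(n)=\int_0^1F(\alpha)e(-n\alpha)\,d\alpha$, where $e(t)=e^{2\pi it}$.

\begin{theorem}\label{thm:Fourier}
For each $\epsilon\in(0,1)$ there is $c=c(\epsilon)>0$ such that the following holds. For all $A>0$, $x\ge3$, $y\ge2$ and all bounded measurable $F:\mathbb R/\mathbb Z\to\mathbb C$,
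\[
\frac1{\Psi(x,y)}\sum_{n\in\mathcal S(x,y)}|\widehat F(n)|\ll_{A,\epsilon}\left(e^{-y^c}+(\log x)^{-A}\right)\|F\|_1+x^{-1+\epsilon}\|F\|_\infty.
\]
\end{theorem}

On the major arcs we use the zero-free half-plane $\Re w>7/8$ for Dirichlet $L$-functions $L(w,\chi)$, proved in a recent preprint of OpenAI \cite{OpenAI}. Theorem \ref{thm:Fourier} does not depend on that result. We have not tried to make $C$ small.

Theorem \ref{thm:Main} does not reach bounded $y$, and so it says nothing about powers of two. Apart from the value of $C$, its range is the limit of what an inequality like Theorem \ref{thm:Fourier} can give. To see this, let $y\le\log\log x$, let $d$ be a power of $2$ in $[\sqrt x/2,\sqrt x]$, and put
\begin{equation}\label{eq:Fejer}
F(\alpha)=\sum_{|j|<J}\left(1-\frac{|j|}J\right)e(dj\alpha)
\end{equation}
with $J=\lceil2x/d\rceil$. Then $\|F\|_1=1$ and $\|F\|_\infty\ll\sqrt x$. The mean of $|\widehat F|$ over $\mathcal S(x,y)$ is at least $\Psi(\sqrt x,y)/(2\Psi(x,y))$, which is $\gg2^{-\pi(y)}$ by Ennola's estimate \cite[Chapter III.5]{Tenenbaum}. Thus not even a single factor $\log x$ can be saved in this range.

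\section{Key Ideas}
The minor arc contribution to $R(n)$ is a Fourier coefficient $\widehat F(n)$. The norm $\|F\|_1$ exceeds the main term by a power of $\log x$, while $\|F\|_\infty/x$ is smaller than the main term by a small power of $x$. As in \cite{BKW} we argue by duality, and so we must bound $\int|FU|$, where $U$ is an exponential sum over $\mathcal S(x,y)$ with unknown bounded coefficients.

No useful pointwise bound for $U$ is available. It is enough, however, to save a large power of $\log x$ outside a set of measure $x^{-1+\epsilon}$. Large deviation bounds for $\sum_je(2^j\alpha)$ play a similar part in the work of Heath-Brown and Puchta \cite{HBP} and of Pintz and Ruzsa \cite{PR} on sums of two primes and powers of two.

Suppose that $G$ is the average of those terms of $U$ with $n=dv$, where $d$ is fixed and $v$ is well spread modulo $r$. By Parseval's identity, $G$ can be large at only about $r^\epsilon$ of the $r$ points $\alpha+h/(dr)$. On the other hand, a sum over multiples of $dr$ takes the same value at all of these points. Along a chain of divisors $d_1\mid d_2\mid\dots$ the savings therefore multiply. If the chain reaches nearly to $x$, then its averages are almost all large only on a set of measure $x^{-1+O(\epsilon)}$. This use of translations by $h/(dr)$ comes from Host's proof \cite{Host} of Rudolph's theorem \cite{Rudolph} on measures invariant under multiplication by $2$ and $3$. Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} gave effective versions of that theorem.

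To combine the averages, we reveal the factorization of a random smooth number a little at a time. The partial products form the chain. At each stage there is some chance that no further primes from the current block will appear, and in that event the smallest primes spread out the unrevealed factor. If many of the averages along the chain are small, then the random number very probably falls into one of them. This gives an arbitrary power of $\log x$ once $y$ is a large power of $\log\log x$.

\section{Initial Considerations}\label{sec:Initial}
Throughout we write $L=\log x$. For the circle method we put $X=x^{1/k}$, $P=x^{1/100}$ and
\[
S(\alpha)=\sum_{p\le X}(\log p)e(p^k\alpha).
\]
We let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the union of the arcs $|\alpha-a/q|\le P/(qx)$ with $1\le a\le q\le P$ and $(a,q)=1$. These arcs are disjoint for large $x$. We let $\mathfrak m$ be the complement of $\mathfrak M$. With a star denoting a sum over reduced residue classes, we define
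\[
V(q,a)=\sideset{}{^*}\sum_{b\bmod q}e\left(\frac{ab^k}q\right),\qquad
\mathfrak s(q,n)=\frac1{\phi(q)^s}\sideset{}{^*}\sum_{a\bmod q}V(q,a)^se\left(-\frac{an}q\right),
\]
and
\begin{equation}\label{eq:Singular}
\mathfrak S(n)=\sum_{q\ge1}\mathfrak s(q,n).
\end{equation}

The rest of this section prepares for Theorem \ref{thm:Fourier}. We fix $\epsilon$, put $\delta=\epsilon/10$, and allow implied constants to depend on $\epsilon$. Since $|\widehat F(n)|\le\|F\|_1$, we may suppose that $x$ and $y$ are large in terms of $\epsilon$. If $y>L^{1/\delta}$ then $\Psi(x,y)\ge x^{1-2\delta}$ by \eqref{eq:PsiSize}. In this case the Cauchy--Schwarz inequality and Parseval's identity bound the mean of $|\widehat F|$ by
\[
\left(\frac{\|F\|_1\|F\|_\infty}{\Psi(x,y)}\right)^{1/2}\le x^{-\delta}\|F\|_1+x^{-1+3\delta}\|F\|_\infty,
\]
which is sufficient. We therefore assume that $y\le L^{1/\delta}$.

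We set
\begin{equation}\label{eq:Parameters}
H=\min\left\{(\log L)^{3/2},\,y^{\delta/20}\right\},\quad z=H^{10/\delta},\quad Q=e^{H^2},\quad\eta=e^{-H^{3/4}}.
\end{equation}
Then $H$ is large, $z\le y^{1/2}$, and
\begin{equation}\label{eq:LogY}
\log y\ll H^{2/3}.
\end{equation}
We define the saddle point $\sigma>0$ by
\[
\sum_{p\le y}\ell(p)=L,\qquad\text{where }\ell(p)=\frac{\log p}{p^\sigma-1},
\]
and we put $Z=\prod_{p\le y}(1-p^{-\sigma})^{-1}$. Hildebrand and Tenenbaum \cite[Theorem 1]{HT} showed that
\[
\Psi(x,y)=\frac{x^\sigma Z}{\sigma\sqrt{2\pi\phi_2}}\left(1+O\left(\frac{\log y}L+\frac{\log y}y\right)\right),\qquad
\phi_2=\sum_{p\le y}\frac{p^\sigma(\log p)^2}{(p^\sigma-1)^2}.
\]
Each term of $\sigma^2\phi_2$ is at most $1$, and so
\begin{equation}\label{eq:Rankin}
x^\sigma Z\ll y^{1/2}\Psi(x,y).
\end{equation}
We let $\bn$ be a random $y$-smooth number with $\PP(\bn=n)=n^{-\sigma}/Z$. The exponents of the primes in $\bn$ are independent, and $\PP(p^j\mid\bn)=p^{-j\sigma}$.

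We distinguish \textit{Case I}, in which $\sigma\le1/H$, from \textit{Case II}, in which $\sigma>1/H$. In both cases we put $w=(\sigma L)^{2/3}$.

\begin{lemma}\label{lem:Sigma}
We have $\sigma\le1-\delta/2$ and $z^{3/2}\le\sigma L\le\pi(y)$, so that $z\le w\le y^{2/3}$. In Case I we have $\pi(y)\le2L/H$. In Case II we have $w\ge L^{1/2}$ and $H=(\log L)^{3/2}$.
\end{lemma}
\begin{proof}
If $\sigma>1-\delta/2$ then $L=\sum\ell(p)\ll y^{\delta/2}\le L^{1/2}$, which is impossible. Since $\ell(p)\le1/\sigma$, we have $\sigma L\le\pi(y)$.

In Case I we have $\sigma\log y\le1$ by \eqref{eq:LogY}, so $\ell(p)\ge1/(2\sigma)$. Hence $\sigma L\ge\pi(y)/2\ge z^{3/2}$ and $\pi(y)\le2L/H$.

In Case II we have $\sigma L>L/H\ge L^{3/4}\ge z^{3/2}$. Thus $y\ge w\ge L^{1/2}$, and the first term gives the minimum in \eqref{eq:Parameters}.
\end{proof}

We partition the primes in $(w,y]$ into \textit{blocks} $\mathcal P_1,\dots,\mathcal P_m$, and we attach a set $\mathcal D_i$ to each block.
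\begin{itemize}
\item In Case I each block is a single prime $p$. We let $q_i$ be the least power of $p$ exceeding $e^H$, and we put $\mathcal D_i=\{1,q_i,q_i^2,\dots\}$.
\item In Case II we have $\ell(p)<H$ for every $p$. We may therefore choose the blocks so that $\sum_{p\in\mathcal P_i}\ell(p)$ is at most $2H$ for all $i$, and at least $H$ for $i<m$. We put $\mathcal D_i=\{1\}$.
\end{itemize}
Each $y$-smooth number factors as $n=n_0n_1\cdots n_m$, where $n_0$ is $w$-smooth and $n_i$ is composed of primes from $\mathcal P_i$. The corresponding factors $\bn_0,\dots,\bn_m$ of $\bn$ are independent.

A \textit{node of level $i$}, for $1\le i\le m$, is a tuple $\nu=(e_1,\dots,e_i)$ in which each $e_j$ is composed of primes from $\mathcal P_j$ and $e_i\in\mathcal D_i$. We put $d(\nu)=e_1\cdots e_i$. We say that $n$ \textit{visits} $\nu$ if $n_j=e_j$ for all $1\le j<i$ and $e_i\mid n_i$. If in addition $n_i=e_i$, we say that $n$ \textit{turns} at $\nu$.

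We list the nodes visited by $n$ as $\nu_1,\dots,\nu_N$, ordered first by level and then by the size of the last entry. The following property is immediate from the definitions.
\begin{itemize}
\item[$(\ast)$] If $n$ visits $\nu$, then $\nu$ alone determines the earlier nodes visited by $n$, and which of them $n$ turns at.
\end{itemize}
We write $d_j=d(\nu_j)$ and $d_{N+1}=n/n_0$. Then $1=d_1\mid d_2\mid\dots\mid d_{N+1}$. We call the quotients $r_j=d_{j+1}/d_j$ the \textit{steps} of $n$. If $\nu_j$ has level $i$, then $r_j$ is composed of primes from $\mathcal P_i$.

Finally, we call a $y$-smooth number $n$ \textit{regular} if $x^{1-\delta}<n\le x$, if $n_0\le x^\delta$, and if every step of $n$ is at most $Q$.

\section{Proof of Theorems}
We need four propositions. The first three are proved in Sections \ref{sec:Large}--\ref{sec:Major}. In the first two we keep the assumptions of Section \ref{sec:Initial}.

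\begin{proposition}\label{prop:Large}
Let $b(n)$ be complex numbers supported on the regular integers, with $|b(n)|\le1$, and let $U(\alpha)=\EE\,b(\bn)e(\bn\alpha)$. Then there is a measurable function $W\ge0$ such that
\[
|U(\alpha)|\le2\eta+W(\alpha)\quad\text{for all }\alpha,\qquad\int_0^1W(\alpha)\,d\alpha\le x^{-1+5\delta}.
\]
\end{proposition}

\begin{proposition}\label{prop:Irregular}
All but $O(e^{-H/3}\Psi(x,y))$ elements of $\mathcal S(x,y)$ are regular.
\end{proposition}

\begin{proposition}\label{prop:Major}
For $1\le n\le x$ we have
\[
\int_{\mathfrak M}S(\alpha)^se(-n\alpha)\,d\alpha=M(n)+O\left(x^{s/k-1-1/150}\right).
\]
Moreover $\mathfrak S(n)\gg1$ if $n$ is admissible.
\end{proposition}

The fourth collects classical estimates.

\begin{proposition}\label{prop:Minor}
We have
\[
\int_0^1|S(\alpha)|^s\,d\alpha\ll x^{s/k-1}L^{O(1)},\qquad\sup_{\alpha\in\mathfrak m}|S(\alpha)|^s\ll x^{s/k-1/201}.
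\]
\end{proposition}
\begin{proof}
The first bound follows from the logarithmic form of Hua's lemma \cite[Theorem 4]{Hua}, which states that
\[
\int_0^1\Big|\sum_{n\le X}e(n^k\alpha)\Big|^{2^k}d\alpha\ll X^{2^k-k}(\log X)^{O(1)}.
\]
If $\alpha\in\mathfrak m$, then Dirichlet's theorem gives a reduced fraction $a/q$ with $P<q\le x/P$ and $|\alpha-a/q|<q^{-2}$. For $k=1$ Vinogradov's bound \cite[Theorem 3.1]{Vaughan} is
\[
S(\alpha)\ll\left(xq^{-1/2}+x^{4/5}+x^{1/2}q^{1/2}\right)L^4.
\]
For $k\ge2$ Harman's bound \cite[Theorem 1]{Harman} is
\[
S(\alpha)\ll X^{1+o(1)}\left(q^{-1}+X^{-1/2}+qX^{-k}\right)^{4^{1-k}}.
\]
In each of our three cases $|S(\alpha)|^s\ll X^{s+o(1)}P^{-1/2}$, which gives the second bound.
\end{proof}

We first prove Theorem \ref{thm:Fourier}. For regular $n$ we choose $b(n)$ of modulus $1$ with $\overline{b(n)}\widehat F(n)=|\widehat F(n)|$, and for other $n$ we put $b(n)=0$. Every $n\in\mathcal S(x,y)$ has $x^\sigma Z\,\PP(\bn=n)\ge1$. Hence \eqref{eq:Rankin} and Proposition \ref{prop:Large} give
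\begin{align*}
\sum_{n\text{ regular}}|\widehat F(n)|&\le x^\sigma Z\int_0^1F(\alpha)\overline{U(\alpha)}\,d\alpha\\
&\ll y^{1/2}\Psi(x,y)\left(\eta\|F\|_1+x^{-1+5\delta}\|F\|_\infty\right).
\end{align*}
By Proposition \ref{prop:Irregular} the other elements of $\mathcal S(x,y)$ contribute $O(e^{-H/3}\Psi(x,y)\|F\|_1)$. We have $y^{1/2}\le x^\delta$, and by \eqref{eq:Parameters} and \eqref{eq:LogY}
\[
y^{1/2}\eta+e^{-H/3}\ll\exp\left(-\tfrac12H^{3/4}\right)\ll_A\exp\left(-y^{\delta/30}\right)+L^{-A}.
\]
This proves Theorem \ref{thm:Fourier} with $c=\delta/30$.

For Theorem \ref{thm:Main} we take $\epsilon=1/250$ and $C=2/c(\epsilon)$, so that $e^{-y^c}\le\exp(-(\log L)^2)$. We apply Theorem \ref{thm:Fourier} to $F=S^s1_{\mathfrak m}$. By Propositions \ref{prop:Major} and \ref{prop:Minor}, for every $B>0$ we obtain
\begin{equation}\label{eq:Mean}
\sum_{n\in\mathcal S(x,y)}|R(n)-M(n)|\ll_B\Psi(x,y)\,x^{s/k-1}L^{-B}.
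\end{equation}
The hypothesis on $y$ persists when $x$ is replaced by $x'\in[\sqrt x,x]$. With $B=2A+1$, the estimate \eqref{eq:Mean} for $x'$ shows that \eqref{eq:Asymptotic} fails for $O_A(\Psi(x,y)L^{-A-1})$ of the $y$-smooth numbers in $(x'/2,x']$. The range $(\sqrt x,x]$ is covered by $O(L)$ such intervals. Theorem \ref{thm:Fourier}, applied to \eqref{eq:Fejer} with $d=1$ and $J=\lceil2\sqrt x\rceil$, gives $\Psi(\sqrt x,y)\ll_A\Psi(x,y)L^{-A}$. This proves the first assertion.

For the second assertion, since $\mathfrak S(n)\gg1$, it suffices to show that $\mathcal S(x,y)$ has $\gg\Psi(x,y)L^{-2}$ admissible elements. Given an element of $\mathcal S(x/20,y)$, remove its factors $2$ and $3$ and multiply by $4$ or $20$, so as to reach the class $4$ modulo $24$. Each image has $O(L^2)$ preimages, and $\Psi(x/20,y)\gg\Psi(x,y)$ by \cite[Theorem 3]{HT}. This completes the proof.

\section{The averages $G_\nu$}
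Let $b(n)$ be as in Proposition \ref{prop:Large}. For each node $\nu$ we define
\[
G_\nu(\alpha)=\EE\big(b(\bn)e(\bn\alpha)\bigm|\bn\text{ turns at }\nu\big).
\]
All frequencies in $G_\nu$ are multiples of $d(\nu)$. We say that $\nu$ is \textit{good} for $\alpha$ if $|G_\nu(\alpha)|\le\eta$, and \textit{bad} otherwise. In this section we show that it is rare for many nodes on one chain to be bad. We begin with the distribution of $\bn_0$ in residue classes.

\begin{lemma}\label{lem:Spread}
Suppose that $1\le r\le Q$ and that $r$ has no prime factor up to $w$. Then for every integer $a$
\[
\PP(\bn_0\equiv a\bmod r)\le2zr^{-1+\delta}.
\]
\end{lemma}
\begin{proof}
The exponent of $p$ in $\bn$ has probability generating function
\[
\frac{1-p^{-\sigma}}{1-p^{-\sigma}u}=\exp\Big(\sum_{j\ge1}\frac{p^{-j\sigma}}j(u^j-1)\Big).
\]
For $p\le z$ it is therefore distributed as the sum of a Poisson variable of mean $z^{-\sigma}$ and an independent non-negative integer variable. Since $z\le w$, it follows that $\bn_0$ has the same law as $\mathbf a\,\mathbf p_1\cdots\mathbf p_{\mathbf l}$, where
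\begin{itemize}
\item $\mathbf a$ is a random $w$-smooth number,
\item each $\mathbf p_j$ is uniformly distributed on the primes up to $z$,
\item $\mathbf l$ is a Poisson variable of mean $\lambda=\pi(z)z^{-\sigma}$,
\end{itemize}
and all these variables are independent. By Lemma \ref{lem:Sigma} we have $\lambda\ge z^{\delta/2}/(2\log z)\ge H^4$.

Let $t=\lfloor\log r/\log z\rfloor$, so that $t\le H^2$. Then
\[
\PP(\mathbf l<t)\le e^t\,\EE e^{-\mathbf l}\le e^{t-\lambda/2}\le1/Q\le1/r.
\]
Now condition on a value $\mathbf l\ge t$, on $\mathbf a$, and on the $\mathbf p_j$ with $j>t$. All the factors are coprime to $r$, so the congruence determines $\mathbf p_1\cdots\mathbf p_t$ modulo $r$. This product lies in $[1,r]$, and so it is determined exactly. Since $t/\pi(z)\le z^{-1+\delta}$ and $z^t>r/z$, the conditional probability is at most
\[
t!\,\pi(z)^{-t}\le z^{-(1-\delta)t}\le(z/r)^{1-\delta}.
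\]
Adding the two bounds gives the lemma.
\end{proof}

We put $K=2z\eta^{-2}$.

\begin{lemma}\label{lem:Coset}
Let $\nu$ be a node of level $i$, let $d=d(\nu)$, and let $r\le Q$ be composed of primes from $\mathcal P_i$. For any $\alpha$, the proportion of classes $h\bmod r$ such that $\nu$ is bad for $\alpha+h/(dr)$ is at most $Kr^{-1+\delta}$.
\end{lemma}
\begin{proof}
Write $\PP_\nu$ and $\EE_\nu$ for probability and expectation conditioned on $\bn$ turning at $\nu$. On this event $\bn/d=\bn_0\bn_{i+1}\cdots\bn_m$. These factors remain independent and keep their original laws, and $\bn_{i+1}\cdots\bn_m$ is coprime to $r$. Lemma \ref{lem:Spread} therefore gives $\PP_\nu(\bn/d\equiv a\bmod r)\le2zr^{-1+\delta}$ for every $a$. By Parseval's identity modulo $r$,
\begin{align*}
\frac1r\sum_{h\bmod r}\left|G_\nu\left(\alpha+\frac h{dr}\right)\right|^2
&=\sum_{a\bmod r}\left|\EE_\nu\,b(\bn)e(\bn\alpha)1_{\bn/d\equiv a\bmod r}\right|^2\\
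&\le\sum_{a\bmod r}\PP_\nu(\bn/d\equiv a\bmod r)^2\le2zr^{-1+\delta}.
\end{align*}
The lemma follows by Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:Chain}
Let $n$ be regular, with nodes $\nu_1,\dots,\nu_N$ and steps $r_1,\dots,r_N$. For $I\subseteq\{1,\dots,N\}$, let $\mathcal B_I$ be the set of $\alpha\in\mathbb R/\mathbb Z$ for which every $\nu_j$ with $j\in I$ is bad. Then
\[
\operatorname{meas}(\mathcal B_I)\le\prod_{j\in I}Kr_j^{-1+\delta}.
\]
\end{lemma}
\begin{proof}
We use induction on $|I|$, the empty case being trivial. Let $j=\min I$ and $I'=I\setminus\{j\}$. For $l\in I'$ the number $d_jr_j=d_{j+1}$ divides $d_l$. Hence $G_{\nu_l}$ is invariant under translation by $1/(d_jr_j)$, and so is $\mathcal B_{I'}$. Averaging over these translations gives
\[
\operatorname{meas}(\mathcal B_I)=\int_{\mathcal B_{I'}}\frac1{r_j}\sum_{h\bmod r_j}1_{\mathcal B_{\{j\}}}\left(\alpha+\frac h{d_jr_j}\right)d\alpha.
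\]
By Lemma \ref{lem:Coset} this is at most $Kr_j^{-1+\delta}\operatorname{meas}(\mathcal B_{I'})$.
\end{proof}

We also need to know that the chains are not too long and that turns are not too rare.

\begin{lemma}\label{lem:Turn}
Each $n\in\mathcal S(x,y)$ visits at most $3L/H$ nodes. For every node $\nu$ we have
\[
\PP(\bn\text{ turns at }\nu\mid\bn\text{ visits }\nu)\ge z/L.
\]
\end{lemma}
\begin{proof}
In Case I, $n$ visits at most $1+(\log n_i)/H$ nodes of level $i$. The total is at most $\pi(y)+L/H\le3L/H$, by Lemma \ref{lem:Sigma}. In Case II it visits $m\le L/H+1$ nodes.

If $\nu$ has level $i$, then in both cases the conditional probability equals $\prod_{p\in\mathcal P_i}(1-p^{-\sigma})$. In Case I we have $\sigma\log p\le1$, so this is at least $\frac12\sigma\log p\ge\sigma\ge z/L$. In Case II we use $-\log(1-p^{-\sigma})\le\ell(p)/\log p$. By Lemma \ref{lem:Sigma} the product is then at least
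\[
\exp(-2H/\log w)\ge\exp\left(-4(\log L)^{1/2}\right)\ge z/L.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop:Large}}\label{sec:Large}
We put $T=\delta L/H^2$, so that $Q^T=x^\delta$, and we define
\[
W(\alpha)=\PP(\bn\text{ is regular and visits fewer than $T$ nodes that are good for }\alpha).
\]

We first prove the pointwise bound. Fix $\alpha$. Let $\mathcal G$ be the set of good nodes $\nu$ such that the integers visiting $\nu$ turn at no earlier good node. This is well defined by $(\ast)$. The events that $\bn$ turns at $\nu$, for $\nu\in\mathcal G$, are disjoint, and their union is the event that $\bn$ turns at some good node. Their contribution to $U(\alpha)$ is
\[
\sum_{\nu\in\mathcal G}\PP(\bn\text{ turns at }\nu)\,G_\nu(\alpha),
\]
which has modulus at most $\eta$. Since $b$ is supported on regular integers, we obtain
\begin{equation}\label{eq:Stop}
|U(\alpha)|\le\eta+\PP(\bn\text{ is regular and turns at no good node}).
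\end{equation}

Let $\mathcal A_j$ be the event that $\bn$ visits at least $j$ good nodes and turns at none of the first $j$ of them. For a node $\nu$, consider the event that $\mathcal A_{j-1}$ holds and $\nu$ is the $j$th good node visited. By $(\ast)$ this is either empty or the whole event that $\bn$ visits $\nu$. As $\nu$ varies these events are disjoint, lie in $\mathcal A_{j-1}$, and cover $\mathcal A_j$. Lemma \ref{lem:Turn} therefore gives $\PP(\mathcal A_j)\le(1-z/L)\PP(\mathcal A_{j-1})$. Thus
\[
\PP(\mathcal A_{\lceil T\rceil})\le e^{-zT/L}=e^{-\delta z/H^2}\le\eta.
\]
The probability in \eqref{eq:Stop} is at most $\PP(\mathcal A_{\lceil T\rceil})+W(\alpha)$, and so $|U(\alpha)|\le2\eta+W(\alpha)$.

We now bound the integral of $W$. Fix a regular $n$, and suppose that fewer than $T$ of its nodes are good for $\alpha$. Let $I$ index the bad ones. Then $\alpha\in\mathcal B_I$ and
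\[
\prod_{j\in I}r_j\ge\frac n{n_0}Q^{-T}\ge x^{1-3\delta}.
\]
There are at most $2^N$ choices of $I$. By Lemma \ref{lem:Chain}, the set of such $\alpha$ has measure at most
\[
(2K)^Nx^{-(1-\delta)(1-3\delta)}\le(2K)^Nx^{-1+4\delta}.
\]
We have $2K\le\exp(3H^{3/4})$ by \eqref{eq:Parameters}, and $N\le3L/H$ by Lemma \ref{lem:Turn}. Hence $(2K)^N\le\exp(9LH^{-1/4})\le x^\delta$. Averaging over $n$ gives $\int W\le x^{-1+5\delta}$, as required.

\section{Proof of Proposition \ref{prop:Irregular}}
Any set $\mathcal E\subseteq\mathcal S(x,y)$ has at most $x^\sigma Z\,\PP(\bn\in\mathcal E)$ elements. We treat the three conditions for regularity in turn, using $\sigma L=w^{3/2}$ and $w\ge z$.

First, we have
\[
\Psi(x^{1-\delta},y)\le x^{(1-\delta)\sigma}Z=e^{-\delta w^{3/2}}x^\sigma Z\le e^{-H}x^\sigma Z.
\]

Secondly, $\EE\,\bn_0^{\sigma/2}=\prod_{p\le w}(1+p^{-\sigma/2})\le2^w$, and so
\[
\PP(\bn_0>x^\delta)\le2^we^{-\delta w^{3/2}/2}\le e^{-H}.
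\]

It remains to consider the steps. In Case I each step is at most $ye^H$, which is at most $Q$ by \eqref{eq:LogY}. In Case II the steps of $n$ are $n_1,\dots,n_m$. Put $\theta=1/(2H)$. Then $\theta\le\sigma-\theta$, and $p^\theta\le2$ for $p\le y$. Hence
\[
p^\sigma-1=p^\theta(p^{\sigma-\theta}-1)+(p^\theta-1)\le3(p^{\sigma-\theta}-1).
\]
It follows that
\[
\log\EE\,\bn_i^\theta=\sum_{p\in\mathcal P_i}\int_{\sigma-\theta}^\sigma\frac{\log p}{p^u-1}\,du\le3\theta\sum_{p\in\mathcal P_i}\ell(p)\le3.
\]
Thus $\PP(\bn_i>Q)\le e^{3-H/2}$. There are at most $L$ blocks, and $L=\exp(H^{2/3})$ in Case II.

Altogether the number of irregular elements of $\mathcal S(x,y)$ is $O(\exp(H^{2/3}-H/2)\,x^\sigma Z)$. The proposition now follows from \eqref{eq:LogY} and \eqref{eq:Rankin}.

\section{Proof of Proposition \ref{prop:Major}}\label{sec:Major}
We begin with the singular series, using the following standard facts (see \cite[Chapter VIII]{Hua}). The function $\mathfrak s(q,n)$ is multiplicative in $q$. For $(a,q)=1$ we have $V(q,a)\ll q^{1/2+o(1)}$. Also $V(p^j,a)=0$ for $p\nmid a$ and $j>\gamma$, where $\gamma=3$ if $p=k=2$, $\gamma=2$ if $p=k=3$, and $\gamma=1$ otherwise.

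\begin{lemma}\label{lem:Singular}
We have $\mathfrak s(q,n)\ll(q,n)q^{-2+1/20}$. If $n$ is admissible then $\mathfrak S(n)\gg1$.
\end{lemma}
\begin{proof}
If $k=1$ then $\mathfrak s(q,n)=\mu^2(q)c_q(n)/\phi(q)^2$, where the Ramanujan sum satisfies $|c_q(n)|\le(q,n)$. If $k=3$ then the bound for $V$ gives $\mathfrak s(q,n)\ll q^{-3+o(1)}$. If $k=2$ and $p$ is odd, then $V(p,a)=(\frac ap)\tau-1$ for a Gauss sum $\tau$ with $\tau^2=\pm p$. Expanding the fourth power gives
\[
(p-1)^4\mathfrak s(p,n)=(p^2\pm6p+1)c_p(n)+O(p^2).
\]
Thus $\mathfrak s(p,n)\ll(p,n)p^{-2}$, and the first claim follows by multiplicativity.

These formulae also show that the Euler factor of $\mathfrak S(n)$ at $p$ is at least $1-O(p^{-2})$. This factor is $p^\gamma\phi(p^\gamma)^{-s}$ times the number of solutions of $b_1^k+\dots+b_s^k\equiv n\pmod{p^\gamma}$ in units. For admissible $n$ there is always a solution, by inspection for $p\le5$ and by the Cauchy--Davenport theorem for $p\ge7$. The second claim follows.
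\end{proof}

By \cite{OpenAI}, no Dirichlet $L$-function has a zero of real part greater than $7/8$. The explicit formula then gives
\[
\sum_{\substack{p\le t\\p\equiv b\bmod q}}\log p=\frac t{\phi(q)}+O(X^{8/9})
\]
uniformly for $0\le t\le X$, $q\le P$ and $(b,q)=1$. Put $v(\beta)=\int_0^Xe(\beta t^k)\,dt$. On the major arc around $a/q$ we have $q(1+x|\beta|)\le2P$, so partial summation yields
\[
S\left(\frac aq+\beta\right)=\frac{V(q,a)}{\phi(q)}v(\beta)+O(PX^{8/9}).
\]
Both $S$ and its approximation are $O(X)$, and $\mathfrak M$ has measure $O(P^2/x)$. Therefore
\begin{align*}
\int_{\mathfrak M}S(\alpha)^se(-n\alpha)\,d\alpha&=\sum_{q\le P}\mathfrak s(q,n)\int_{|\beta|\le P/(qx)}v(\beta)^se(-n\beta)\,d\beta\\
&\qquad+O\left(x^{s/k-1}P^3X^{-1/9}\right).
\end{align*}
Since $X\ge x^{1/3}$, we have $P^3X^{-1/9}\le x^{-1/150}$.

We have $v(\beta)\ll X(1+x|\beta|)^{-1/k}$ and $s/k\ge2$. Extending the inner integral to $\mathbb R$ therefore changes it by $O(x^{s/k-1}q/P)$. For $1\le n\le x$, Fourier inversion gives
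\[
\int_{\mathbb R}v(\beta)^se(-n\beta)\,d\beta=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}n^{s/k-1}.
\]
We also extend the sum to all $q\ge1$. By Lemma \ref{lem:Singular}, the total error from these two extensions, divided by $x^{s/k-1}$, is
\[
\ll\sum_{q\ge1}\frac{(q,n)}{q^{2-1/20}}\left(\frac qP\right)^{9/10}\ll P^{-9/10}\sum_{d\mid n}1\ll x^{-1/150}.
\]
The main term is now $M(n)$, and the proposition follows.

\end{document}
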